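\documentclass{amsart}
\usepackage{amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Almost minimizers are minimizers]{Almost minimizers of the one-phase problem are minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every almost minimizer of the one-phase energy is the unique exact minimizer of an energy with H\"older coefficients. We also show that, locally, the free boundaries of almost minimizers are precisely the free boundaries of Alt--Caffarelli minimizers with a H\"older weight. Both results hold in every dimension, singular points included. The first one extends to the two-phase problem.
\end{abstract}

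\maketitle

\section{Introduction}

This paper deals with the one-phase energy
$$J_Q(u,U):=\int_U\big(|\nabla u|^2+Q^2\chi_{\{u>0\}}\big)\,dx,\qquad u\ge0,$$
where $U\subset\R^n$, $n\geq 2$, and $Q>0$. We write $J$ for $J_1$, and $F(u)$ for the free boundary $\p\{u>0\}$ relative to the domain of $u$. A function $0\le u\in H^1(B_1)$ is an \emph{almost minimizer} for $J_Q$, with constant $\kappa$ and exponent $\beta\in(0,1]$, if
\begin{equation}\label{am}
J_Q(u,B_r(x))\le(1+\kappa r^\beta)\,J_Q(v,B_r(x))
\end{equation}
whenever $\overline{B_r(x)}\subset B_1$ and $v-u\in H^1_0(B_r(x))$.

The theory of minimizers with a H\"older weight $Q$ goes back to Alt and Caffarelli \cite{AC}. Their free boundaries are $C^{1,\alpha}$ outside a singular set, which is rectifiable of codimension $k^*$ by Edelen and Engelstein \cite{EE}. One has $5\le k^*\le7$ by \cite{CJK,JS,DJ}, and $k^*=7$ by the recent preprint \cite{O}.

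Almost minimizers were introduced by David and Toro \cite{DT}, who proved that they are Lipschitz and non-degenerate. David, Engelstein and Toro \cite{DET} obtained uniform rectifiability and partial regularity of the free boundary. De Silva and Savin \cite{DS} gave another approach, in which a comparison principle on balls of definite size takes the place of the equation. These works start from the fact that \eqref{am} yields no Euler--Lagrange equation, and they rebuild the theory of minimizers without one.

We ask how much larger the class of almost minimizers really is. The answer is that it is not larger at all, once H\"older coefficients are allowed. For a vector field $G$ let
$$I_{G,Q}(v,U):=\int_U\big(|\nabla v-G|^2+Q^2\chi_{\{v>0\}}\big)\,dx.$$
Minimizers in $U$ are always taken among the functions $v\ge0$ with the same boundary values.

\begin{thm}\label{T1}
Let $u$ be an almost minimizer for $J$ in $B_1$ and let $R<1$. There exist $\alpha>0$, a vector field $G\in C^{0,\beta/2}(\overline B_R)$ and a positive weight $Q\in C^{0,\alpha}(\overline B_R)$, with $Q=1$ on $F(u)$, such that $u$ is the unique minimizer of $I_{G,Q}$ in $B_R$.

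Conversely, let $u$ minimize $I_{G,Q}$ in $B_1$, with $G$ and $Q>0$ H\"older continuous and $Q=1$ on $F(u)$. Then $u$ is an almost minimizer for $J$ in a neighborhood of each point.
\end{thm}

If only the free boundary is of interest, the field $G$ can be removed, and we are back in the original setting of \cite{AC}.

\begin{thm}\label{T2}
{\rm (a)} Let $u$ be an almost minimizer for $J$ in $B_1$, and suppose that no component of $\{u>0\}$ is compactly contained in $B_1$. For each $R<1$ there exist a positive H\"older weight $Q$ on $\overline B_R$ and a function $h$ such that $h$ is the unique minimizer of $J_Q$ in $B_R$ and
$$\{h>0\}\cap B_R=\{u>0\}\cap B_R.$$

{\rm (b)} If $h$ minimizes $J_Q$ in $B_1$, with $Q>0$ H\"older continuous, then near each point $\{h>0\}$ is the positivity set of an almost minimizer for $J$.
\end{thm}

The hypothesis on the components in (a) is necessary, since minimizers are subharmonic. It holds automatically in small balls (see Section 4). Thus the two classes of free boundaries coincide locally.

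Consequently, every local geometric property of minimizing free boundaries with H\"older weights holds for almost minimizers. For instance, by \cite{EE} the singular set of an almost minimizer is $(n-k^*)$-rectifiable and has locally finite $(n-k^*)$-dimensional Minkowski content. Also $\Delta h=Q\,\mathcal H^{n-1}|_{F(u)}$ by \cite{AC}, so the Poisson kernel of $\{u>0\}$ is H\"older continuous across the singular set.

Theorem \ref{T1} also holds for the two-phase almost minimizers of \cite{DT}, see Theorem \ref{T3}. We do not determine the best exponent $\alpha$. Nor do we settle whether tangent cones to the free boundary are unique at all singular points. Theorem \ref{T2} only shows that this is the same question for the two classes.

The weight $Q$ has a cusp along $F(u)$: it increases like $\dist(\cdot,F(u))^\alpha$ into the zero set and decreases at the same rate into the positivity set. We show that such a cusp pins the free boundary exactly. The difficulty is at singular points, where no asymptotic expansion of $u$ is available to build barriers from. Our argument makes no distinction between regular and singular points. We take any minimizer $v$ of the pinned energy, select a scale at which $v-u$ has a prescribed power size, and exchange $u$ and $v$ in one ball of that scale. The main estimate, Lemma \ref{gain}, shows that in a suitable ball the volume between the two free boundaries is larger, by a power, than the square of $v-u$. The cusp then outweighs the cost of the exchange.

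For the Dirichlet integral alone, Theorem \ref{T1} reduces to the classical $C^{1,\beta/2}$ regularity of almost minimizers \cite{An,G}. The idea of making a given set a minimizer by a potential with opposite signs on its two sides comes from Barozzi, Gonzalez and Tamanini \cite{BGT}. Arguing on the minimizer of a penalized problem is in the spirit of Cicalese and Leonardi \cite{CL}. The comparison of $u$ with harmonic functions in its own positivity set, used in Lemma \ref{harm}, is due to \cite{DET}.

Section 2 contains the pinning theorem. We deduce Theorem \ref{T1} in Section 3 and Theorem \ref{T2} in Section 4. Section 5 treats the two-phase problem.

\section{The pinning theorem}

In this section $u\ge0$ is a Lipschitz function in $B_1$, $0<R<1$, and
$$\Omega:=\{u>0\},\qquad Z:=\{u=0\},\qquad F:=F(u),\qquad d:=\min\{\dist(\cdot,F),1\}.$$
We are given $\gamma\in(0,1]$, a weight $q\in C^{0,\gamma}(B_1)$ with $\inf q>0$, and a field $G\in C^{0,\gamma}(\overline B_R)$. We assume the following, for some $c_0,C_0,r_0>0$.

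\smallskip

(A1) $u\ge c_0d$ in $\Omega\cap B_R$.

\smallskip

(A2) If $x\in F$, $B_r(x)\subset B_1$ and $s\le r\le r_0$, then
$$|Z\cap B_r(x)|\ge c_0r^n,\qquad |\{d\le s\}\cap B_r(x)|\le C_0\,s\,r^{n-1}.$$

(A3) For the same balls, and all $v\geq0$ with $v-u\in H^1_0(B_r(x))$,
$$J_{q(x)}(u,B_r(x))\le J_{q(x)}(v,B_r(x))+C_0r^{n+\gamma}.$$

(A4) $\dv(\nabla u-G)=0$ in $\Omega\cap B_R$.

\smallskip

\noindent For $\Lambda\ge1$ and $0<\alpha\le\gamma$ define the positive weight $Q\in C^{0,\alpha}(\overline B_R)$ by
\begin{equation}\label{Q}
Q^2:=q^2\,(1+\Lambda d^\alpha)\quad\text{in }Z,\qquad\qquad Q^2:=\frac{q^2}{1+\Lambda d^\alpha}\quad\text{in }\Omega .
\end{equation}

\begin{thm}[Pinning]\label{pin}
Assume {\rm (A1)--(A4)}. There is $\alpha>0$, depending only on $n,c_0,\gamma$, such that for all large $\Lambda$ the function $u$ is the unique minimizer of $I_{G,Q}$ in $B_R$.
\end{thm}

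Constants $c,C$ may depend on the data above, but never on $\Lambda$. Notice that
\begin{equation}\label{cusp}
Q^2-q^2\ge c\,d^\alpha\quad\text{in }Z,\qquad\qquad q^2-Q^2\ge c\,d^\alpha\quad\text{in }\Omega.
\end{equation}

We record three consequences of the hypotheses, for small balls close to $B_R$.

First, (A3) and the second inequality in (A2) hold for all centers $x\in Z$, with a larger $C_0$. They are trivial if $B_{2r}(x)$ does not meet $F$. Otherwise $B_r(x)\subset B_{3r}(x')$ for some $x'\in F$.

Second, for $f\in H^1_0(B_R)$ and $t$ small,
\begin{equation}\label{P}
\int_{B_r(x)\cap\{d\le2t\}}f^2\le C\int_{B_{r+6t}(x)\cap\{d\le3t\}}\big(t^2|\nabla f|^2+f^2\chi_Z\big).
\end{equation}
To see this, cover the strip by balls of radius $3t$ centered on $F$, with bounded overlap. Then use the Poincar\'e inequality and the density of $Z$ in each of them.

Third, there is $\sigma\in(0,1)$, depending only on $n$ and $c_0$, with the following property. If $z\in F$, and $g\ge0$ vanishes on $Z$ and satisfies $\Delta g\ge-A$ in $B_r(z)$, then
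\begin{equation}\label{D}
\sup_{B_s(z)}g\le C\Big(\frac sr\Big)^\sigma\Big(\sup_{B_r(z)}g+Ar^2\Big),\qquad s\le r.
\end{equation}
Indeed, the mean value inequality gives $\sup_{B_{r/4}}g\le(1-c)\sup_{B_r}g+CAr^2$, and we iterate.

We denote by $\zeta_t$ a smooth function with values in $[0,1]$, equal to $0$ on $\{d\le t\}$ and to $1$ on $\{d\ge2t\}$, with $|\nabla\zeta_t|\le C/t$ and $|D^2\zeta_t|\le C/t^2$.

\subsection{The deviation from $u$}
A minimizer $v$ of $I_{G,Q}$ in $B_R$, with $v-u\in H^1_0(B_R)$, exists by the direct method. Fix any such $v$, extend it by $u$, and set
$$w:=v-u,\qquad E:=\{u>0\}\,\triangle\,\{v>0\},\qquad X:=\nabla u-G.$$
We regard $w$ as a function on $\R^n$ that vanishes outside $B_R$. Our goal is to show that $w\equiv0$.

\begin{lem}\label{small}
For every ball $B_r(y)\subset\R^n$,
\begin{equation}\label{sup}
\sup_{B_{r/2}(y)}|w|\le C\Big(\fint_{B_r(y)}w^2\Big)^{1/2}+Cr,\qquad \fint_{B_{r/2}(y)}|\nabla w|^2\le \frac C{r^2}\fint_{B_r(y)}w^2+C.
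\end{equation}
Moreover $\|w\|_{L^\infty}\to0$ as $\Lambda\to\infty$, uniformly in the choice of $v$.
\end{lem}

\begin{proof}
Let $k\ge0$, $z:=(\pm w-k)^+$, and let $0\le\eta\le1$ be a cutoff function. The competitor $v\mp\eta^2z$ lies between $u$ and $v$. Hence it can be positive where $v$ vanishes only at points of $\Omega\cap\{\eta z>0\}$, and there $Q\le q$. By minimality,
$$2\int(\nabla z\pm X)\cdot\nabla(\eta^2z)\le\int|\nabla(\eta^2z)|^2+C|\{\eta z>0\}|.$$
Since $X$ is bounded and $\eta^4\le\eta^2$, this gives
$$\int\eta^2|\nabla z|^2\le C\int z^2|\nabla\eta|^2+C|\{\eta z>0\}|.$$
The case $k=0$ is the second inequality in \eqref{sup}. The first one is De Giorgi's local boundedness estimate \cite[Chapter 7]{G}, applied to $w(y+r\,\cdot)/r$.

Now let $\Lambda_j\to\infty$ and let $v_j=u+w_j$ be corresponding minimizers. We have
$$I_{G,Q_j}(v_j,B_R)\le I_{G,Q_j}(u,B_R)\to\int_{B_R}|X|^2.$$
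So a subsequence of $w_j$ converges to some $w_\infty$, weakly in $H_0^1(B_R)$, strongly in $L^2$ and a.e., and
\begin{equation}\label{lim}
\int_{B_R}|\nabla w_\infty+X|^2\le\int_{B_R}|X|^2.
\end{equation}
Also $\int_Zd^\alpha\chi_{\{w_j>0\}}\le C/\Lambda_j$, and $|F\cap B_R|=0$ by (A2). Thus $w_\infty=0$ a.e. in $Z$. By \eqref{P}, the functions $\chi_\Omega\zeta_tw_\infty\in H^1_0(\Omega\cap B_R)$ converge to $w_\infty$ in $H^1$ as $t\to0$. Then (A4) gives $\int X\cdot\nabla w_\infty=0$, and \eqref{lim} forces $w_\infty=0$. By \eqref{sup}, $\limsup\|w_j\|_{L^\infty}\le Cr$ for every $r>0$.
\end{proof}

From now on we suppose that $w\not\equiv0$. The function
$$m(\rho):=\sup_{y\in\R^n}\Big(\fint_{B_\rho(y)}w^2\Big)^{1/2}$$
is continuous for $\rho>0$, and it stays away from $0$ as $\rho\to0$. Let $\rho_*$ be a small constant, to be chosen independently of $\Lambda$. For $\Lambda$ large we have $m(\rho_*)<\rho_*^{1+\gamma/4}$ by Lemma \ref{small}. Hence there is $\rho<\rho_*$ such that
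\begin{equation}\label{rho}
m(\rho)=\rho\, b,\qquad b:=\rho^{\gamma/4}.
\end{equation}
Put $\tau:=b^{2/(n+2)}$. Applying \eqref{sup} with $r=\tau\rho$ we find
$$\|w\|_{L^\infty}\le C\tau^{-n/2}\rho b+C\tau\rho\le C\tau\rho .$$
We can therefore fix $t=C_1\tau\rho$ so that $\|w\|_{L^\infty}\le c_0t/4$. By (A1),
\begin{equation}\label{half}
|w|\le u/2\qquad\text{in }\Omega\cap\{d\ge t/2\}.
\end{equation}
For $\rho_*$ small we have $10t\le\rho$.

\subsection{A power gain}
The next lemma is the main step of the proof.

\begin{lem}\label{gain}
There is a constant $K$ such that, if $\rho_*$ is small, then for some $x\in Z$
$$\int_{B_{K\rho}(x)}\big(|\nabla w|^2+\chi_E\big)\ge c\,\tau^{-\sigma}b^2\rho^n .$$
\end{lem}

\begin{proof}
Let $K:=2L$, with $L\ge 24$ to be chosen, and let
$$e:=\sup_{x\in Z}\ \rho^{-n}\int_{B_{K\rho}(x)}\big(|\nabla w|^2+\chi_E\big).$$
We must show that $m(\rho)^2\le C\tau^\sigma\rho^2e$.

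\smallskip

{\it Step 1: $w^2$ is subharmonic away from $F$.} Let $\varphi\in C_c^\infty(\Omega\cap\{d>t/2\})$. By \eqref{half}, for $|\eps|$ small, $v+\eps\varphi w$ is admissible and has the same positivity set as $v$. Hence $\int(\nabla v-G)\cdot\nabla(\varphi w)=0$. Subtracting (A4) we get $\int\nabla w\cdot\nabla(\varphi w)=0$. This means that
$$\Delta(w^2)=2|\nabla w|^2\ge0\qquad\text{in }\Omega\cap\{d>t/2\},$$
also across $\p B_R$. Consequently $f:=\chi_\Omega\zeta_tw^2\in H^1(\R^n)$ satisfies
$$\Delta f\ge-\mu\quad\text{in }\R^n,\qquad \mu:=C\big(|\nabla w|^2+t^{-2}w^2\big)\chi_{\{d\le2t\}}.$$
Since $w=0$ in $Z\setminus E$ and $|w|\le Ct$, we have $w^2\chi_Z\le Ct^2\chi_E$. So \eqref{P} gives
\begin{equation}\label{mu}
\int_{B_{L\rho}(x)}\mu\le C\rho^ne\qquad\text{for }x\in F.
\end{equation}
The same two facts, together with $w^2\le f+w^2\chi_{\{d\le2t\}}+w^2\chi_Z$, give
\begin{equation}\label{mM}
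m(\rho)^2\le M+Ct^2e,\qquad M:=\max_{y}\fint_{B_\rho(y)}f .
\end{equation}
It remains to prove that $M\le C\tau^\sigma\rho^2e$. We may assume $M>0$.

\smallskip

{\it Step 2: localization.} The function $y\mapsto\fint_{B_\rho(y)}f$ is continuous, compactly supported, and subharmonic in $\{d>2\rho\}$. It therefore attains its maximum at a point where $d\le2\rho$. Thus there is $x\in F$ with
$$M\le C\fint_{B_{3\rho}(x)}f.$$
By covering, $\fint_{B_{L\rho}(x)}f\le CM$. So we can pick $s\in(L\rho/2,L\rho)$ with $\fint_{\p B_s(x)}f\le CM$. Here $C$ does not depend on $L$.

Let $U:=\Omega\cap B_s(x)$, and let $\psi$ be harmonic in $U$ with $\psi-f\in H^1_0(U)$. Extended by $0$, the function $\psi$ is non-negative and subharmonic in $B_s(x)$, with trace $f$. Hence $\psi\le CM$ in $B_{s/2}(x)$, and by \eqref{D}
$$\psi\le CL^{-\sigma}M\qquad\text{in }B_{3\rho}(x).$$

\smallskip

{\it Step 3: the source is close to $F$.} Let $g\in H^1_0(U)$ solve $-\Delta g=\chi_{B_{3\rho}(x)}$ in $U$, and extend it by $0$. Then $0\le g\le CL^2\rho^2$ and $\Delta g\ge-1$ in $\R^n$. By \eqref{D},
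$$g\le C(L)\,\tau^\sigma\rho^2\qquad\text{in }\{d\le2t\},$$
and this set contains the support of $\mu$. Using \eqref{mu},
$$\int_{B_{3\rho}(x)}(f-\psi)=\int_U\nabla g\cdot\nabla(f-\psi)=\int\nabla g\cdot\nabla f\le\int g\,\mu\le C(L)\,\tau^\sigma\rho^{n+2}e.$$
Together with Step 2 this yields
$$M\le CL^{-\sigma}M+C(L)\,\tau^\sigma\rho^2e.$$
We fix $L$ so that $CL^{-\sigma}\le1/2$. We then require $\rho_*$ to be small enough for all the balls above to be covered by (A2). The lemma follows from \eqref{mM}.
\end{proof}

\subsection{Exchanging $u$ and $v$}
Let $x$ be the point given by Lemma \ref{gain}, and let $B:=B_{4K\rho}(x)$. This ball meets $B_R$. Notice that $\int_Bw^2\le Cb^2\rho^{n+2}$ by \eqref{rho}, and that $\rho^\gamma=b^4$.

\begin{lem}\label{swap}
Let $\theta:\R^n\to[0,\pi/2]$ be Lipschitz and vanish outside $B$, and let $\varphi:=\sin^2\theta$. Then
$$\int\varphi(1-\varphi)|\nabla w|^2+c\int_{E\cap\{\varphi=1\}}d^\alpha\ \le\ C\,|E\cap\{0<\varphi<1\}|+C\int w^2|\nabla\theta|^2+Cb^4\rho^{n}.$$
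\end{lem}

\begin{proof}
Set $v_1:=v-\varphi w$ and $u_1:=u+\varphi w$. Both are convex combinations of $u$ and $v$. We add the inequality $I_{G,Q}(v,B_R)\le I_{G,Q}(v_1,B_R)$ to (A3), written for the competitor $u_1$ in $B$. The result is
$$0\le T_1+T_2+T_3+C\rho^{n+\gamma},$$
where
\begin{align*}
T_1&:=\int|\nabla v_1|^2-|\nabla v|^2+|\nabla u_1|^2-|\nabla u|^2=-2\int\nabla(\varphi w)\cdot\nabla\big((1-\varphi)w\big),\\
T_2&:=2\int G\cdot\nabla(\varphi w),\\
T_3&:=\int Q^2\big(\chi_{\{v_1>0\}}-\chi_{\{v>0\}}\big)+q(x)^2\big(\chi_{\{u_1>0\}}-\chi_{\{u>0\}}\big).
\end{align*}
Since $|\nabla\varphi|^2=4\varphi(1-\varphi)|\nabla\theta|^2$,
\begin{align*}
T_1&=\int-2\varphi(1-\varphi)|\nabla w|^2-2(1-2\varphi)\,w\,\nabla\varphi\cdot\nabla w+2w^2|\nabla\varphi|^2\\
&\le\int-\varphi(1-\varphi)|\nabla w|^2+6w^2|\nabla\theta|^2 .
\end{align*}

In $T_2$ we may subtract from $G$ its value at a point of $B\cap B_R$. As $\int_B|\nabla w|^2\le C\rho^n$ by \eqref{sup}, we get
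$$T_2\le C\rho^\gamma\int_B\big(|\nabla w|+|w||\nabla\theta|\big)\le C\rho^{n+\gamma}+\int w^2|\nabla\theta|^2 .$$

The integrand of $T_3$ vanishes outside $E\cap\{\varphi>0\}$. On $E\cap\{0<\varphi<1\}$ it is at most $C$, because a point of $E$ where $v=0$ belongs to $\Omega$, and there $Q\le q$. On $E\cap\{\varphi=1\}$ we have $v_1=u$ and $u_1=v$. There the integrand equals
$$\big(Q^2-q(x)^2\big)\big(\chi_{\{u>0\}}-\chi_{\{v>0\}}\big)\le-c\,d^\alpha+C\rho^\gamma,$$
by \eqref{cusp}. Adding the three estimates proves the lemma.
\end{proof}

\noindent{\it Proof of Theorem \ref{pin}.} Define
$$\nu:=\frac{2\sigma}{n+2},\qquad \alpha:=\frac{\nu\gamma}{24},\qquad a(s):=\rho^{-n}|E\cap B_s(x)|,$$
so that $\tau^\sigma=b^\nu$. Taking $\rho_*$ small makes $b$ as small as we wish.

We first use Lemma \ref{swap} with $\theta=\pi/4$ in $B_{K\rho}(x)$, $\theta=0$ outside $B_{2K\rho}(x)$, and $|\nabla\theta|\le C/\rho$. It gives
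$$\rho^{-n}\int_{B_{K\rho}(x)}|\nabla w|^2\le Ca(2K\rho)+Cb^2.$$
Comparing with Lemma \ref{gain} we find, for $b$ small,
\begin{equation}\label{a}
a(2K\rho)\ge c\,b^{2-\nu}.
\end{equation}

Next let $N:=\lceil b^{-\nu/3}\rceil$ and $s_j:=2K\rho\,(1+j/N)$. Since $a(4K\rho)\le C$, we have $a(s_N)\le b^{-2}a(s_0)$. So for some $j<N$,
$$a(s_{j+1})\le b^{-2/N}a(s_j)\le\Big(1+\frac{C|\log b|}N\Big)a(s_j).$$
Write $\bar a:=a(s_j)$. By (A2), at least half of the set $E\cap B_{s_j}(x)$ lies in $\{d\ge c\,\bar a\rho\}$. We use Lemma \ref{swap} again, now with $\theta=\pi/2$ in $B_{s_j}(x)$, $\theta=0$ outside $B_{s_{j+1}}(x)$, and $|\nabla\theta|\le CN/\rho$. We obtain
$$c\,\bar a\,(\bar a\rho)^\alpha\le C\,\bar a\,\frac{|\log b|}N+CN^2b^2 .$$
Dividing by $\bar a$ and using \eqref{a},
$$(\bar a\rho)^\alpha\le C\,b^{\nu/3}|\log b|.$$
On the other hand $\bar a\rho\ge b^{2+4/\gamma}\ge b^{6/\gamma}$, so the left side is at least $b^{\nu/4}$. This is a contradiction when $\rho_*$ is small. Hence, for $\Lambda$ large, every minimizer $v$ equals $u$. \qed

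\section{Almost minimizers as minimizers}

In this section we prove Theorem \ref{T1}. We rely on the following known facts. Let $u$ be an almost minimizer (in particular, a minimizer) for $J_q$ in $B_1$, with $q>0$ H\"older continuous. Then on compact subsets of $B_1$:

\smallskip

(F1) $u$ is Lipschitz, and $u\ge c\,d$ in $\Omega$ \cite[Theorems 5.1 and 10.2]{DT}.

\smallskip

(F2) $\Omega$ is locally NTA \cite[Theorem 2.3]{DET}. That is, for $x\in F$ and $r$ small, both $\Omega\cap B_r(x)$ and $Z\cap B_r(x)$ contain a ball of radius $cr$, and nearby points of $\Omega$ are joined by Harnack chains in $\Omega$.

\smallskip

(F3) $F$ is locally Ahlfors regular of dimension $n-1$ \cite[Theorems 4.2 and 4.3]{DET}.

\smallskip

\noindent Restrict $u$ to a ball $B_{R'}$ with $R<R'<1$, and dilate this ball to $B_1$. Then (F1)--(F3) imply (A1) and (A2). Property (A3) follows from \eqref{am}, because $J_q(u,B_r(x))\le Cr^n$. We make this reduction without further mention. What is left is to construct $G$.

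\begin{lem}\label{pot}
Assume {\rm (A2)}, and let $|g|\le Cd^{\gamma-1}$ in $B_R$, with $0<\gamma<1$. Then $g=\dv G$ in $B_R$ for some $G\in C^{0,\gamma}(\overline B_R)$.
\end{lem}

\begin{proof}
Extend $g$ by $0$. We have $\int_{B_r(x)}|g|\le Cr^{n-1+\gamma}$ for every ball. This is clear if $d(x)\ge2r$, and otherwise we sum (A2) over the dyadic layers of $d$. Let $G$ be the gradient of the Newtonian potential of $g$. For $s=|x-y|$,
\begin{align*}
|G(x)-G(y)|\le{}& C\int_{B_{2s}(x)}|g(z)|\big(|x-z|^{1-n}+|y-z|^{1-n}\big)\,dz\\
&+Cs\int_{\R^n\setminus B_{2s}(x)}|g(z)|\,|x-z|^{-n}\,dz .
\end{align*}
Summing over dyadic annuli, both terms are at most $Cs^\gamma$.
\end{proof}

\begin{lem}\label{field}
Let $u$ be an almost minimizer for $J_q$. There is $G\in C^{0,\beta/2}(\overline B_R)$ with $\dv G=\Delta u$ in $\Omega\cap B_R$ and $\dv G=0$ in $B_R\setminus\overline\Omega$.
\end{lem}

\begin{proof}
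Take a Whitney cover of $\Omega\cap\overline B_R$ by balls $B^j$ of radius $r_j$. The balls have bounded overlap, $4B^j\subset\Omega$, and $d$ is comparable to $r_j$ in $4B^j$. Let $\varphi_j\in C_c^\infty(B^j)$ be a partition of unity with $|\nabla\varphi_j|\le C/r_j$.

In any ball $B_s(y)\subset 2B^j$ the harmonic replacement $\bar u$ of $u$ is positive. Hence \eqref{am} gives
\begin{equation}\label{rep}
\int_{B_s(y)}|\nabla(u-\bar u)|^2\le Cs^{n+\beta}.
\end{equation}
Let $e_j$ be the difference between $u$ and its harmonic replacement in $2B^j$. Then $\int_{2B^j}|\nabla e_j|^2\le Cr_j^{n+\beta}$. Since $u-e_j$ is harmonic, $e_j$ also satisfies \eqref{rep}, with its own harmonic replacements. Campanato's iteration yields
$$[\nabla e_j]_{C^{0,\beta/2}(B^j)}\le C,\qquad |\nabla e_j|\le Cr_j^{\beta/2}\quad\text{in }B^j.$$
It follows that $G_1:=\sum\varphi_j\nabla e_j$ is bounded by $Cd^{\beta/2}$ and belongs to $C^{0,\beta/2}(\overline B_R)$. In $\Omega\cap B_R$ we have
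$$\dv G_1=\Delta u+g,\qquad g:=\sum\nabla\varphi_j\cdot\nabla e_j,\qquad|g|\le Cd^{\beta/2-1}.$$
We subtract from $G_1$ the field associated to $g$ by Lemma \ref{pot}.
\end{proof}

\noindent{\it Proof of Theorem \ref{T1}.} The first assertion follows from Lemma \ref{field} and Theorem \ref{pin}, with $q\equiv1$ and $\gamma=\beta/2$.

For the converse, let $G,Q\in C^{0,\alpha}$. Consider a small ball $B_r(x)$ in a fixed compact set, and a competitor $v$, which we may take non-negative. We omit the ball from the notation. Minimality gives
$$J_Q(u)\le J_Q(v)+2\int(G-G(x))\cdot\nabla(u-v).$$
Since $\nabla v=0$ a.e. in $\{v=0\}$, we have $\int|\nabla v|\le CJ_Q(v)$, and likewise for $u$. Therefore
\begin{equation}\label{conv}
J_Q(u)\le J_Q(v)+Cr^\alpha\big(J_Q(u)+J_Q(v)\big).
\end{equation}
So $u$ is locally an almost minimizer for $J_Q$, and (F1) applies to it. We now pass from $J_Q$ to $J$.

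If $\dist(x,F)\le2\sqrt r$, then $|Q^2-1|\le Cr^{\alpha/2}$ in the ball, and \eqref{am} for $J$ follows from \eqref{conv}. If the ball lies in $Z$, then $J(u)=0$. In the remaining case $u\ge k:=c\sqrt r$ in the ball. The Poincar\'e inequality for $(k-v)^+$ gives
$$k^2\,|\{v=0\}|\le Cr^2\int_{\{v<k\}}|\nabla v|^2 .$$
Hence $\tilde v:=\max\{v,k\}$ satisfies $J(\tilde v)\le J(v)$ when $r$ is small. Both $u$ and $\tilde v$ are positive, so the volume terms cancel in \eqref{conv} written for $\tilde v$. We conclude that $J(u)\le(1+Cr^\alpha)J(\tilde v)\le(1+Cr^\alpha)J(v)$. \qed

\section{The free boundary}

Here we prove Theorem \ref{T2}. We first justify that the hypothesis in part (a) holds in $B_r(x)$ whenever $x\in F$ and $r$ is small. By (F2), the set $\Omega\cap B_{Cr}(x)$ contains a point outside $B_r(x)$. This point can be joined inside $\Omega$ to every point of $\Omega\cap B_r(x)$. Hence no component of $\Omega$ is contained in $B_r(x)$.

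The next lemma transfers (A3) between two functions with the same positivity set.

\begin{lem}\label{transfer}
Let $u$ be Lipschitz and satisfy {\rm (A3)} with weight $q$. Let $h\ge0$ have the same positivity set as $u$, and let $\lambda\in C^{0,\gamma}$ be bounded below by a positive constant. Suppose that for $x\in F$ and $r$ small,
\begin{equation}\label{close}
\int_{B_r(x)}r^{-2}|h-\lambda(x)u|^2+|\nabla(h-\lambda(x)u)|^2\le Cr^{n+2\gamma}.
\end{equation}
Then $h$ satisfies {\rm (A3)} with weight $\lambda q$ on compact subsets.
\end{lem}

\begin{proof}
After dividing $h$ by $\lambda(x)$ we may assume $\lambda(x)=1$. Let $v\ge0$ coincide with $h$ outside $B_r(x)$. Let $\varphi$ be a standard cutoff, equal to $1$ in $B_r(x)$ and supported in $B_{2r}(x)$. We use $u_1:=u+\varphi(v-u)$ as a competitor for $u$ in $B_{2r}(x)$.

In the annulus, $u_1=u+\varphi(h-u)$ has the same positivity set as $u$. By \eqref{close}, the energies of $u_1$ and $u$ in the annulus differ by at most $Cr^{n+\gamma}$. So do the energies of $h$ and $u$ in $B_r(x)$. Since $u_1=v$ in $B_r(x)$, the claim follows.
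\end{proof}

Let now $u$ be as in Theorem \ref{T2}(a). For a ball $B\Subset B_1$, let $h_B$ be the harmonic function in $\Omega\cap B$ with $h_B-u\in H^1_0(\Omega\cap B)$, extended by $0$ to $Z$. It is subharmonic in $B$, and it vanishes continuously on $F\cap B$ by (F2). By hypothesis, each component of $\Omega\cap B$ has a boundary point in $\Omega\cap\p B$. Therefore $\{h_B>0\}\cap B=\Omega\cap B$.

\begin{lem}\label{harm}
Let $h:=h_{B_{R''}}$, with $R'<R''<1$. There exist $\gamma>0$ and a positive function $\lambda\in C^{0,\gamma}(\overline B_{R'})$ such that \eqref{close} holds for $x\in F\cap\overline B_{R'}$ and $r$ small.
\end{lem}

\begin{proof}
Fix such an $x$ and write $h_r:=h_{B_r(x)}$. The functions $u$ and $h_r$ have the same positivity set. So \eqref{am} and the Poincar\'e inequality give
\begin{equation}\label{hr}
\int_{B_r(x)}r^{-2}|u-h_r|^2+|\nabla(u-h_r)|^2\le Cr^{n+\beta}.
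\end{equation}
By (F2), the boundary Harnack principle of Jerison and Kenig \cite{JK} applies to $h$ and $h_r$. It says that, for some $\sigma_1>0$ and all $s\le cr$, there is a number $\lambda(x,s)>0$ with
$$\Big|\frac h{\lambda(x,s)}-h_r\Big|\le C\Big(\frac sr\Big)^{\sigma_1}h_r\qquad\text{in }B_{2s}(x).$$
Given $s$ small, we choose $r$ so that $s=r^{1+\eps}$, with $\eps:=\beta/(2n+4)$. Then $r^{n+2+\beta}=s^{n+2}r^{\beta/2}$, and \eqref{hr} gives $\int_{B_{2s}(x)}h_r^2\le Cs^{n+2}$. The function $h/\lambda(x,s)-h_r$ is harmonic in $\Omega$ and vanishes on $Z$, so it satisfies the Caccioppoli inequality in $B_{2s}(x)$. Combining these facts with \eqref{hr},
\begin{equation}\label{hs}
\int_{B_s(x)}s^{-2}\Big|\frac h{\lambda(x,s)}-u\Big|^2+\Big|\nabla\Big(\frac h{\lambda(x,s)}-u\Big)\Big|^2\le Cs^{n+2\gamma},
\end{equation}
with $\gamma:=\min\{\eps\sigma_1,\beta/4\}/(1+\eps)$.

By (F1) and (F2), $\int_{B_s(x)}u^2$ is comparable to $s^{n+2}$. Hence \eqref{hs} implies
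$$\Big|\log\frac{\lambda(x,s)}{\lambda(x',s')}\Big|\le Cs^\gamma\qquad\text{if }B_{s'}(x')\subset B_s(x)\text{ and }s'\ge s/4 .$$
It follows that $\lambda(x,s)$ converges as $s\to0$ to a positive limit $\lambda(x)$, with relative error $Cs^\gamma$. It also follows that $\log\lambda\in C^{0,\gamma}(F\cap\overline B_{R'})$. We extend $\log\lambda$ to a H\"older function on $\overline B_{R'}$. Now \eqref{close} follows from \eqref{hs}.
\end{proof}

\noindent{\it Proof of Theorem \ref{T2}.} (a) Take $h$ and $\lambda$ from Lemma \ref{harm}, with $R'>R$. We check (A1)--(A4) for $h$ in a ball between $B_R$ and $B_{R'}$, with $q=\lambda$ and $G=0$.

Since $h$ is subharmonic, \eqref{close} gives $h\le C\dist(\cdot,F)$ near $F$. So $h$ is Lipschitz, by interior estimates. If $y\in\Omega$ and $\dist(y,F)=s$ is small, then \eqref{close} and (F1) give
$$h(y)=\fint_{B_s(y)}h\ge c\fint_{B_s(y)}u-Cs^{1+\gamma}\ge cs .$$
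Away from $F$, the function $h$ is bounded below in $\Omega\cap\overline B_R$ by compactness. This proves (A1). Property (A2) depends only on $\Omega$. Property (A3) is Lemma \ref{transfer}, and (A4) holds because $h$ is harmonic in $\Omega$. Theorem \ref{pin} gives the conclusion.

(b) Let $Q\in C^{0,\gamma}$ with $\gamma<1$. The minimizer $h$ is harmonic in $\Omega=\{h>0\}$, and it satisfies (A1)--(A3) with $q=Q$. We may assume that $F\neq\emptyset$, since otherwise $h$ is zero or a positive harmonic function, and we can take $u=0$ or $u=1$. Let $\lambda$ be the Whitney extension of the restriction of $1/Q$ to $F$. It is positive, belongs to $C^{0,\gamma}$, and satisfies
$$|\nabla\lambda|\le Cd^{\gamma-1},\qquad|D^2\lambda|\le Cd^{\gamma-2}\qquad\text{off }F.$$
Set $u:=\lambda h$. Then $u$ is Lipschitz and satisfies (A1) and (A2). For $x\in F$,
$$|u-\lambda(x)h|\le Cr^{1+\gamma},\qquad|\nabla u-\lambda(x)\nabla h|\le Cr^\gamma\qquad\text{in }B_r(x).$$
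By Lemma \ref{transfer}, with the roles of $u$ and $h$ exchanged, $u$ satisfies (A3) with weight $1$. Moreover
$$|\Delta u|=|2\nabla\lambda\cdot\nabla h+h\Delta\lambda|\le Cd^{\gamma-1}\qquad\text{in }\Omega,$$
so Lemma \ref{pot} provides a field $G$ for which (A4) holds. By Theorem \ref{pin}, $u$ minimizes $I_{G,\tilde Q}$ in $B_R$, for a H\"older weight $\tilde Q$ equal to $1$ on $F$. The second part of Theorem \ref{T1} shows that $u$ is an almost minimizer for $J$ near each point of $B_R$. Since $R<1$ is arbitrary, the proof is complete. \qed

\section{The two-phase problem}

We end with the sign-changing case. Let $q_+,q_->0$ be H\"older continuous. Following \cite{DT}, almost minimizers for the energy
$$\int|\nabla v|^2+q_+^2\chi_{\{v>0\}}+q_-^2\chi_{\{v<0\}}$$
are defined by \eqref{am}, with no sign restriction.

\begin{thm}\label{T3}
Let $u$ be a two-phase almost minimizer in $B_1$, and let $R<1$. There exist a H\"older field $G$ and positive H\"older weights $Q_\pm$ on $\overline B_R$, with $Q_\pm=q_\pm$ on $\p\{\pm u>0\}$, such that $u$ is the unique minimizer in $u+H^1_0(B_R)$ of
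$$\int_{B_R}|\nabla v-G|^2+Q_+^2\chi_{\{v>0\}}+Q_-^2\chi_{\{v<0\}}.$$
\end{thm}

\begin{proof}
Let $\Omega^\pm:=\{\pm u>0\}$ and $Z^\pm:=B_1\setminus\Omega^\pm$, and let $d_\pm$ be the truncated distance to $\p\Omega^\pm\cap B_1$. The function $u$ is locally Lipschitz \cite[Theorem 8.1]{DT}. Since both weights are positive, the other results quoted in (F1)--(F3) apply to each phase. Thus $u^+$ and $u^-$ satisfy (A1) and (A2), and the two-phase form of (A3) holds in all small balls.

The proof of Lemma \ref{field} applies to each phase. The sum $G$ of the two resulting fields satisfies $\dv(\nabla u-G)=0$ in $(\Omega^+\cup\Omega^-)\cap B_R$. Define $Q_\pm$ by \eqref{Q}, using $q_\pm$, $d_\pm$ and $\Omega^\pm$. For a minimizer $v$ put $w:=v-u$ and
$$w_\pm:=v^\pm-u^\pm,\qquad E^\pm:=\{\pm u>0\}\,\triangle\,\{\pm v>0\},\qquad E:=E^+\cup E^- .$$
We go through the steps of Section 2.

In Lemma \ref{small}, a competitor lying between $u$ and $v$ can enlarge the phase $\{\pm v>0\}$ only inside $\Omega^\pm$, where $Q_\pm\le q_\pm$. So \eqref{sup} holds. In the limit $\Lambda\to\infty$ the function $w_\pm$ vanishes on $Z^\pm$, and therefore $\int X\cdot\nabla w_\pm=0$. Hence $\|w\|_{L^\infty}\to0$ as before. We choose $\rho$, $b$, $\tau$ and $t$ in the same way.

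For Lemma \ref{gain}, observe that
$$|w|=|w_+|+|w_-|,\qquad|\nabla w_\pm|\le|\nabla w|+C\chi_E,\qquad w_\pm=0\ \text{ in }Z^\pm\setminus E .$$
Moreover $w_\pm=\pm w$ in $\Omega^\pm\cap\{d_\pm>t/2\}$, and there $w^2$ is subharmonic by the argument of Step 1. The proof of the lemma thus applies to $w_+$ and to $w_-$, with $e$ now a supremum over all centers. It bounds the averages of $w_\pm^2$ on balls of radius $\rho$ by $C\tau^\sigma\rho^2e$. Adding the two bounds gives the conclusion of the lemma for $w$.

In Lemma \ref{swap} the terms $T_1$ and $T_2$ are unchanged. The term $T_3$ is a sum over the two phases, and its integrand vanishes outside $E$. On $E\cap\{0<\varphi<1\}$ the integrand is at most $C$. On $E\cap\{\varphi=1\}$ it is at most
$$-c\,\big(d_+^\alpha\chi_{E^+}+d_-^\alpha\chi_{E^-}\big)+C\rho^\gamma .$$
So the lemma holds with $d:=\min\{d_+,d_-\}$. This function satisfies the second inequality in (A2) on all small balls, and the proof of Theorem \ref{pin} ends as before.
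\end{proof}

\begin{thebibliography}{CJK}

\bibitem[AC]{AC} H.W. Alt, L.A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981), 105--144.

\bibitem[An]{An} G. Anzellotti, \emph{On the $C^{1,\alpha}$-regularity of $\omega$-minima of quadratic functionals}, Boll. Un. Mat. Ital. C (6) 2 (1983), 195--212.

\bibitem[BGT]{BGT} E. Barozzi, E. Gonzalez, I. Tamanini, \emph{The mean curvature of a set of finite perimeter}, Proc. Amer. Math. Soc. 99 (1987), 313--316.

\bibitem[CJK]{CJK} L.A. Caffarelli, D. Jerison, C.E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004), 83--97.

\bibitem[CL]{CL} M. Cicalese, G.P. Leonardi, \emph{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. 206 (2012), 617--643.

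\bibitem[DET]{DET} G. David, M. Engelstein, T. Toro, \emph{Free boundary regularity for almost-minimizers}, Adv. Math. 350 (2019), 1109--1192.

\bibitem[DT]{DT} G. David, T. Toro, \emph{Regularity of almost minimizers with free boundary}, Calc. Var. Partial Differential Equations 54 (2015), 455--524.

\bibitem[DJ]{DJ} D. De Silva, D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009), 1--21.

\bibitem[DS]{DS} D. De Silva, O. Savin, \emph{Almost minimizers of the one-phase free boundary problem}, arXiv:1901.02007.

\bibitem[EE]{EE} N. Edelen, M. Engelstein, \emph{Quantitative stratification for some free-boundary problems}, Trans. Amer. Math. Soc. 371 (2019), 2043--2072.

\bibitem[G]{G} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem[JK]{JK} D. Jerison, C.E. Kenig, \emph{Boundary behavior of harmonic functions in non-tangentially accessible domains}, Adv. Math. 46 (1982), 80--147.

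\bibitem[JS]{JS} D. Jerison, O. Savin, \emph{Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. 25 (2015), 1240--1257.

\bibitem[O]{O} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint (2026), github.com/openai/math.

\end{thebibliography}

\end{document}
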